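\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.025in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fG}{\mathfrak G}
\newcommand{\eps}{\varepsilon}

\title{\bf Locality of the critical probability without transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schramm conjectured, and Easo and Hutchcroft proved, that the critical probability of Bernoulli bond percolation is continuous in the local topology on transitive graphs that are not one-dimensional. We show that the approximating graphs need no symmetry at all. Let $(G_n)_{n\geq1}$ be arbitrary infinite graphs satisfying a common isoperimetric inequality of dimension greater than one, and suppose that around every vertex they agree with a transitive graph $G$ up to a radius tending to infinity. Then $p_c(G_n)\to p_c(G)$. If the $G_n$ are finite, then $p_c(G)$ is the threshold for the appearance of clusters of linear size. In particular, the critical probability of $d$-regular graphs of large girth is asymptotic to $1/(d-1)$ under a polynomial isoperimetric inequality, in place of the usual assumption of nonamenability or expansion.

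These results follow from a finite-size criterion for supercriticality that is valid on every bounded degree graph of isoperimetric dimension greater than one. Its proof is elementary, and gives as a special case a short proof of Schramm's conjecture.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a connected graph of bounded degree, which may be finite or infinite. In \textbf{Bernoulli-$p$ bond percolation} each edge is open with probability $p$, independently of the others, and the components of the open subgraph are called \textbf{clusters}. We write $\bP_p=\bP_p^G$ for the law of this model, $K_A$ for the set of vertices whose cluster meets $A\subseteq V$, and $B(v,r)$ for the ball of radius $r$ around $v$. When $G$ is infinite, the \textbf{critical probability} $p_c(G)$ is the infimum of those $p$ for which an infinite cluster exists with positive probability. When $G$ is transitive we fix a vertex $o$ and put $\theta_G(p)=\bP_p(|K_o|=\infty)$.

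Schramm's locality conjecture \cite[Conjecture 1.2]{BNP} predicts that $p_c$ is determined, to any prescribed accuracy, by a large ball in the graph, provided that the graph has no global bottlenecks. It was formulated for transitive graphs, where the absence of bottlenecks amounts to superlinear growth, and in that form it is now a theorem of Easo and Hutchcroft \cite{EH}. The principle itself makes no reference to symmetry, however, and neither did the first evidence for it: Benjamini, Nachmias, and Peres \cite{BNP} showed that every uniformly nonamenable $d$-regular graph of large girth, transitive or not, has $p_c$ close to $1/(d-1)$. In this paper we prove locality for general graphs, with nonamenability relaxed to an arbitrarily weak polynomial isoperimetric inequality.

For $W\subseteq V$, let $\partial W$ be the set of edges with exactly one endpoint in $W$. Given an integer $M\geq2$ and $a,\alpha\in(0,1]$, let $\fG(M,a,\alpha)$ be the class of connected graphs with degrees at most $M$ such that
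\begin{equation}\label{eq:iso}
|\partial W|\geq a\min\{|W|,|V\setminus W|\}^{\alpha}\qquad\text{for every finite $W\subseteq V$.}
\end{equation}
This is an isoperimetric inequality of dimension $1/(1-\alpha)>1$; the case $\alpha=1$ is that of nonamenable graphs and expanders. We say that a sequence of graphs $G_n=(V_n,E_n)$ \textbf{converges uniformly locally} to a transitive graph $G$ if, for each $r$ and all sufficiently large $n$, every ball of radius $r$ in $G_n$ is isomorphic as a rooted graph to the ball $B(o,r)$ of $G$. For transitive $G_n$ this is ordinary local convergence. Throughout the paper we read $|V|/m$ as $\infty$ when $V$ is infinite.

\begin{theorem}\label{thm:locality}
Let $(G_n)_{n\geq1}$ be a sequence in $\fG(M,a,\alpha)$ converging uniformly locally to an infinite transitive graph $G$.
\begin{enumerate}
\item If the graphs $G_n$ are infinite, then $p_c(G_n)\to p_c(G)$ as $n\to\infty$.
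\item Whether the graphs $G_n$ are finite or infinite, we have for every $p\neq p_c(G)$ that
\[
\lim_{m\to\infty}\limsup_{n\to\infty}\sup_{v\in V_n}\Bigl|\bP_p^{G_n}\bigl(|K_v|\geq |V_n|/m\bigr)-\theta_G(p)\Bigr|=0.
\]
\end{enumerate}
\end{theorem}

The theorem applies, for instance, to Schreier graphs of subgroups that are not normal. Taking $G$ to be a tree gives the following.

\begin{corollary}\label{cor:girth}
Let $d\geq3$ and let $(G_n)_{n\geq1}$ be infinite $d$-regular graphs in $\fG(d,a,\alpha)$ whose girth tends to infinity. Then $p_c(G_n)\to1/(d-1)$.
\end{corollary}

Infinite transitive graphs that are not one-dimensional satisfy \eqref{eq:iso} with $\alpha=1/3$ and a universal $a$, so Theorem~\ref{thm:locality} contains Schramm's conjecture; see Section~\ref{sec:locality}. Without transitivity, \eqref{eq:iso} cannot be replaced by a growth hypothesis, even an exponential one; see Remark~\ref{rem:growth}.

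Let us describe what was known before. For transitive graphs, the subject goes back to the slab theorem of Grimmett and Marstrand \cite{GM}. Locality was proven for Cayley graphs of abelian groups by Martineau and Tassion \cite{MT}, for graphs of uniform exponential growth by Hutchcroft \cite{Hut20}, for certain graphs of intermediate growth by Hermon and Hutchcroft \cite{HH}, for graphs of polynomial growth by Contreras, Martineau, and Tassion \cite{CMT}, and in general in \cite{EH}. Site percolation is treated by Tran and Nguyen \cite{TN}. These arguments use symmetry heavily. The proofs in \cite{Hut20,HH,EH} rest on the two-ghost inequality of \cite{Hut20}, and hence on the mass-transport principle, while those in \cite{CMT,EH} use the structure theory of groups of polynomial growth.

The non-transitive results closest to ours assume linear isoperimetry. Besides \cite{BNP}, these include the work of Alon, Benjamini, and Stacey \cite{ABS}, Krivelevich, Lubetzky, and Sudakov \cite{KLS}, and Sarkar \cite{Sarkar} on the giant component in expanders. In that setting one can do more than we do here: the local convergence need only hold around most vertices, and the giant is unique. Beringer, Pete, and Tim\'ar \cite{BPT} showed that locality fails for general unimodular random graphs, and proved it for certain special classes of them. To our knowledge, Theorem~\ref{thm:locality} and Corollary~\ref{cor:girth} are new for every $\alpha<1$.

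We deduce Theorem~\ref{thm:locality} from a finite-size criterion in which no transitive graph appears. Let $\P$ be the standard monotone coupling of the measures $\bP_p$, and let $K_A^p$ denote the set $K_A$ at parameter $p$.

\begin{theorem}\label{thm:criterion}
For every $M\geq2$ and $\eps\in(0,1]$ there exists $\delta>0$ with the following property. For every $a,\alpha\in(0,1]$ and $r\geq0$ there exist $N,C<\infty$ and $c>0$ such that if $G\in\fG(M,a,\alpha)$ and $p\in(0,1)$ satisfy
\begin{equation}\label{eq:criterion}
\bP_p\bigl(|K_{B(v,r)}|\geq N\bigr)\geq1-\delta\qquad\text{for every $v\in V$,}
\end{equation}
and if $q=1-(1-p)^{1+\eps}$, then
\begin{equation}\label{eq:conclusion}
\P\bigl(|K_A^p|\geq m\text{ and }|K_A^q|<|V|/m\bigr)\leq C\exp\bigl(-cm^{\alpha/4}\bigr)
\end{equation}
for every finite nonempty $A\subseteq V$ and every $m\geq1$.
\end{theorem}

Note that $q<1$ and $q\leq p+\eps$, and that \eqref{eq:criterion} concerns only balls of radius $r+N$. Thus a condition that can be checked at one bounded scale ensures that, after a small increase in $p$, almost every large cluster is infinite, or of linear size if $G$ is finite.

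\begin{remark}\label{rem:uniform}
An infinite graph is said to \textbf{percolate uniformly} at $p$ if $\inf_v\bP_p(|K_{B(v,r)}|=\infty)\to1$ as $r\to\infty$; see \cite{HPS,Schonmann}. In this case \eqref{eq:criterion} holds for some $r$ and every $N$. Conversely, taking $A$ to be a ball and $m=|A|$ in \eqref{eq:conclusion} shows that \eqref{eq:criterion} implies uniform percolation at $q$. The criterion therefore characterizes the threshold for uniform percolation on every infinite graph in $\fG(M,a,\alpha)$.
\end{remark}

Since \eqref{eq:criterion} is insensitive to isolated defects, we also obtain the following stability result, in which the defects may be placed adversarially.

\begin{corollary}\label{cor:damage}
Let $G$ be an infinite transitive graph that is not one-dimensional and in which every edge lies on a cycle. For every $\eps>0$ there exists $R<\infty$ such that $p_c(G\setminus F)\leq p_c(G)+\eps$ for every set $F$ of edges at pairwise distance at least $R$.
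\end{corollary}

\noindent\textbf{Proof sketch.}
Suppose we know that every moderately large connected set is very likely to be joined to at least $N$ vertices. Following Aizenman and Barsky \cite{AB}, colour each vertex green with probability slightly larger than $1/N$. Every such set is then very likely to be joined to a green vertex. We show that, after sprinkling, the probability that a given cluster has $s$ vertices and contains no green vertex is roughly at most $\exp(-s^\alpha)$. But a fixed set of $s$ vertices avoids the green vertices with probability roughly $\exp(-s/N)$, which is far larger as long as $s\ll N^{1/(1-\alpha)}$. So clusters of size between $N$ and $N^{1+\alpha/2}$ are very rare, and we have recovered our assumption with $N^{1+\alpha/2}$ in place of $N$. The scales grow doubly exponentially. This is fast enough to absorb the cost of letting the amount of sprinkling tend to zero summably. Inductions over rapidly growing scales with summable sprinkling also appear in \cite{EH}, with a very different induction step.

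\subsection{The ghost-cut inequality}

We now state the inequality that drives the induction. It holds on every connected graph of bounded degree. It is convenient to write $p=1-e^{-\beta}$, and from here on a subscript $\beta$ refers to this parametrization. The \textbf{ghost field} $\cG$ of intensity $h>0$ contains each vertex independently with probability $1-e^{-h}$, and its elements are called \textbf{green}. We write $\bP_{\beta,h}$ for the joint law of the percolation configuration and an independent ghost field. If $Z\subseteq V$ has finite complement and $S\subseteq V\setminus Z$, let
\[
\Phi(S,Z)=\min\bigl\{|\partial W|:S\subseteq W\subseteq V\setminus Z\bigr\}
\]
be the size of the smallest cut between $S$ and $Z$. Given $M\geq2$ and $\eps\in(0,1]$, we set
\begin{equation}\label{eq:constants}
\sigma_\eps=\eps/M\qquad\text{and}\qquad\delta_\eps=(\sigma_\eps/12)^{2/\eps}.
\end{equation}

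\begin{theorem}\label{thm:ghostcut}
Let $G$ be a connected graph with degrees at most $M$, and let $\beta\geq1/M$, $h>0$, $\eps\in(0,1]$, and $b\in\{1,2,\ldots\}$. Suppose that each vertex $v$ belongs to a connected set $\Sigma_v$ of at most $b$ vertices such that
\begin{equation}\label{eq:seeds}
\bP_{\beta,h}\bigl(K_{\Sigma_v}\cap\cG=\varnothing\bigr)\leq\delta_\eps.
\end{equation}
Then
\[
\bP_{(1+3\eps)\beta,h}\bigl(K_A\cap(\cG\cup Z)=\varnothing\text{ and }\Phi(K_A,Z)\geq u\bigr)\leq2\exp\bigl(-\sigma_\eps^{16b}u\bigr)
\]
for every finite nonempty $A\subseteq V$, every nonempty $Z\subseteq V$ with finite complement, and every $u>0$.
\end{theorem}

The method of proof of Theorem~\ref{thm:ghostcut} is due to Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST}, who used it to establish supercritical sharpness on transitive graphs; its last step comes from \cite{Hut23}. They start from the existence of an infinite cluster. We run their exploration with a ghost field in place of infinity, and keep track of the dependence of the constant on $\eps$ and $b$. The new point of the present paper is that in this form the estimate improves its own hypothesis, so that it can be used to construct the infinite cluster.

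\section{Proof of the ghost-cut inequality}\label{sec:ghostcut}

In this section we work under the hypotheses of Theorem~\ref{thm:ghostcut} and fix the set $Z$. We abbreviate $\sigma=\sigma_\eps$ and $\delta=\delta_\eps$, and put $\eta=\eps\beta$. Thus $\eta\geq\sigma$ and $\sigma\leq1/M\leq1/2$. Recall that the union of independent configurations with parameters $\beta$ and $\beta'$ has parameter $\beta+\beta'$.

For $S\subseteq V\setminus Z$, let $\Psi(S)$ be the number of edges in $\partial S$ whose endpoint outside $S$ is connected to $\cG\cup Z$ by an open path in $V\setminus S$, possibly of length zero. This quantity depends neither on the edges touching $S$ nor on the colours of the vertices of $S$.

\begin{lemma}\label{lem:touches}
Let $S\subseteq V\setminus Z$ and let $t$ be an integer with $0\leq t\leq\sigma^{14b}\,\Phi(S,Z)$. Then
\[
\bP_{\beta+2\eta,h}\bigl(\Psi(S)\geq t\bigr)\geq(1-\sigma/4)^t.
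\]
\end{lemma}

\begin{proof}
Write the configuration as $\omega\cup\xi\cup\zeta$, where the three layers are independent with parameters $\beta$, $\eta$, and $\eta$. Let $\ell=\lceil\sigma^{-4b-5}\rceil$. Since $2b\leq\sigma^{-b}$, $\ell\leq\sigma^{-4b-6}$, and $M\leq\sigma^{-1}$, we have
\begin{equation}\label{eq:budget}
1+2b\ell M^{b+1}\leq\sigma^{-6b-8}\leq\sigma^{-14b}.
\end{equation}
We explore in rounds, each of which either succeeds or fails. We maintain two sets $R,D\subseteq V\setminus S$, starting from $R=Z$ and $D=\varnothing$, such that the following hold after $i$ successful rounds.
\begin{enumerate}
\item[(a)] $Z\subseteq R$, and every vertex of $R$ is connected to $\cG\cup Z$ by an $(\omega\cup\xi\cup\zeta)$-open path in $V\setminus S$.
\item[(b)] At least $i$ edges join $S$ to $R$, and $|D|\leq2b\ell i$.
\item[(c)] We have examined $\omega$ only on edges touching $R$, $\xi$ only on edges with both endpoints in $R$, $\zeta$ only on edges with both endpoints in $D$, and colours only in $R$.
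\end{enumerate}
We stop when a round fails, or when at least $t$ edges join $S$ to $R$. In the latter case $\Psi(S)\geq t$ by (a). At most $t$ rounds are played by (b), so it suffices to define a round that succeeds with conditional probability at least $1-\sigma/4$. Suppose therefore that $i$ rounds have succeeded and that fewer than $t$ edges join $S$ to $R$. In particular, $i<t$.

\medskip\noindent\emph{Step 1: two probabilities.}
Let $U=V\setminus(S\cup R)$, which is finite, and let $T$ be the set of vertices of $U$ that are adjacent to $S$. For $\Sigma\subseteq V\setminus S$, let $C(\Sigma)$ be the set of vertices connected to $\Sigma\cap U$ by an open path in $U$. Regarding $R$ as fixed, and using an independent sample from $\bP_{\beta,h}$, define
\begin{align*}
x(\Sigma)&=\bP_{\beta,h}\bigl(C(\Sigma)\cap T=\varnothing\bigr),\\
y(\Sigma)&=\bP_{\beta,h}\bigl(\text{no open path in $V\setminus S$ connects $\Sigma$ to $\cG\cup R$}\bigr).
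\end{align*}
Both events are decreasing, and both probabilities are nonincreasing in $\Sigma$. For $v\notin S$, let $\Sigma'_v$ be the component of $v$ in the subgraph induced by $\Sigma_v\setminus S$.

Suppose that both events occur for $\Sigma=\Sigma'_v$. Then the set of vertices connected to $\Sigma'_v$ in $V\setminus S$ avoids $R$, and so equals $C(\Sigma'_v)$. It contains no green vertex and no neighbour of $S$. Since $\Sigma_v$ is connected, it follows that $\Sigma'_v=\Sigma_v$ and that $K_{\Sigma_v}=C(\Sigma'_v)$ contains no green vertex. The Harris inequality and \eqref{eq:seeds} therefore give $x(\Sigma'_v)y(\Sigma'_v)\leq\delta$, so that
\begin{equation}\label{eq:sqrt}
\min\{x(\Sigma'_v),y(\Sigma'_v)\}\leq\sqrt\delta\qquad\text{for every $v\notin S$.}
\end{equation}
Moreover, $x(\Sigma'_v)=0$ for $v\in T$ and $y(\Sigma'_v)=0$ for $v\in R$.

\medskip\noindent\emph{Step 2: choosing seeds.}
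Call $\Sigma\subseteq V\setminus S$ a \textbf{seed} if it is connected, has at most $2b$ vertices, and satisfies $x(\Sigma),y(\Sigma)\leq\sqrt\delta$. We claim that for every set $D'$ with $|D'|\leq2b\ell t$ there is a seed disjoint from $D'$.

Let $F=\{v:\Sigma_v\cap D'\neq\varnothing\}$. Each vertex of $F$ is within distance $b-1$ of $D'$, so $|F|\leq M^b|D'|$. Suppose that $G$ has no path from $T$ to $R$ avoiding $S\cup F$. Let $W$ be the union of $S$ with the set of vertices that can be reached from $T\setminus F$ by a path of $G$ in $U\setminus F$. Then $S\subseteq W\subseteq V\setminus Z$, and every edge of $\partial W$ either touches $F$ or joins $S$ to $R$. By \eqref{eq:budget},
\[
\Phi(S,Z)\leq|\partial W|<t+M|F|\leq t\bigl(1+2b\ell M^{b+1}\bigr)\leq\sigma^{-14b}t,
\]
contrary to our assumption on $t$. So there is a path $v_0,\ldots,v_k$ from $T$ to $R$ avoiding $S\cup F$. Let $j\geq1$ be minimal such that $y(\Sigma'_{v_j})\leq\sqrt\delta$. Then $x(\Sigma'_{v_{j-1}})\leq\sqrt\delta$, either because $j=1$ or by \eqref{eq:sqrt}. Hence $\Sigma'_{v_{j-1}}\cup\Sigma'_{v_j}$ is a seed disjoint from $D'$, as claimed.

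Since $|D|+2b\ell\leq2b\ell t$, we may apply the claim repeatedly to obtain $\ell$ seeds that are disjoint from each other and from $D$. We choose these seeds, and a spanning tree of each, by a deterministic rule depending only on $R$ and $D$.

\medskip\noindent\emph{Step 3: playing the round.}
Examine $\zeta$ on the $\ell$ spanning trees and add the vertices of the seeds to $D$. The round fails if no tree is entirely $\zeta$-open. Since $1-e^{-\eta}\geq\sigma/2\geq\sigma^2$, it follows from (c) that this has conditional probability at most
\[
(1-\sigma^{4b})^\ell\leq\exp(-\sigma^{-5})\leq\sigma^5\leq\sigma/12.
\]
Otherwise, let $\Sigma$ be the first seed whose tree is $\zeta$-open. Explore $C=C(\Sigma)$ in the layer $\omega$, examine the colours of the vertices of $C$, and examine $\xi$ on the edges between $C$ and $R$. By (c), none of these variables has been examined before. The round succeeds if both of the following hold:
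\begin{enumerate}
\item[(i)] $C$ meets $T$;
\item[(ii)] $\Sigma$ meets $R$, or $C$ contains a green vertex, or some edge between $C$ and $R$ is $\xi$-open.
\end{enumerate}
Condition (i) fails with probability $x(\Sigma)\leq\sqrt\delta\leq\sigma/12$. To treat (ii) we may assume that $\Sigma\cap R=\varnothing$. Let $I$ be the indicator that $C$ contains no green vertex, and let $J$ be the number of edges between $C$ and $R$. Then $y(\Sigma)=\bE[Ie^{-\beta J}]$, and Jensen's inequality shows that (ii) fails with probability
\[
\bE\bigl[Ie^{-\eta J}\bigr]=\bE\bigl[(Ie^{-\beta J})^\eps\bigr]\leq y(\Sigma)^\eps\leq\delta^{\eps/2}=\sigma/12.
\]
Altogether the round fails with conditional probability at most $\sigma/4$.

If it succeeds, we replace $R$ by $R\cup C$. The set $\Sigma\cup C$ is connected by $(\omega\cup\zeta)$-open paths in $V\setminus S$, so (ii) ensures that (a) is preserved. Condition (i) ensures that (b) is preserved, and (c) is preserved by construction.
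\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghostcut}]
Let $t=\lfloor\sigma^{14b}u\rfloor$. Let $\omega_1$ and $\chi$ be independent configurations with parameters $\beta+2\eta$ and $\eta$, so that $\omega_1\cup\chi$ has parameter $(1+3\eps)\beta$. Let $K$ be the set $K_A$ in $\omega_1\cup\chi$, compute $\Psi$ in $\omega_1$, and consider the event
\[
\cE=\bigl\{K\cap(\cG\cup Z)=\varnothing\text{ and }\Psi(K)\geq t\bigr\}.
\]
For each $S\subseteq V\setminus Z$, the event $\{K=S,\ S\cap\cG=\varnothing\}$ is determined by the edges touching $S$ and the colours in $S$, and is therefore independent of $\Psi(S)$. Summing over those $S$ with $\Phi(S,Z)\geq u$ and applying Lemma~\ref{lem:touches} gives
\begin{equation}\label{eq:lower}
\P(\cE)\geq(1-\sigma/4)^t\,\P\bigl(K\cap(\cG\cup Z)=\varnothing\text{ and }\Phi(K,Z)\geq u\bigr).
\end{equation}

For an upper bound, let $\cR$ be the set of vertices connected to $\cG\cup Z$ in $\omega_1$, and let $K'$ be the set of vertices connected to $A\setminus\cR$ by $(\omega_1\cup\chi)$-open paths in $V\setminus\cR$. On $\cE$ we have $K\cap\cR=\varnothing$, and hence $K=K'$. So on this event there are at least $t$ edges between $K'$ and $\cR$, and all of them are $\chi$-closed. The pair $(K',\cR)$ is determined by $\omega_1$, by $\cG$, and by the restriction of $\chi$ to the edges that do not touch $\cR$. Conditioning on this information yields $\P(\cE)\leq e^{-\eta t}\leq e^{-\sigma t}$.

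Since $1-\sigma/4\geq e^{-\sigma/2}$, it follows from \eqref{eq:lower} that the probability we wish to bound is at most
\[
e^{-\sigma t/2}\leq e^{\sigma/2}\exp\bigl(-\tfrac12\sigma^{14b+1}u\bigr)\leq2\exp\bigl(-\sigma^{16b}u\bigr).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We first remove the ghost field from Theorem~\ref{thm:ghostcut}. Write $L_\eps=\log(2/\delta_\eps)$, and note that $L_\eps\geq1$. In the next lemma, the two conditions involving $|V|$ are vacuous when $G$ is infinite.

\begin{lemma}\label{lem:gap}
Let $G\in\fG(M,a,\alpha)$, $\beta\geq1/M$, $\eps\in(0,1]$, $b\in\{1,2,\ldots\}$, and $N\geq4$. Suppose that each vertex $v$ belongs to a connected set $\Sigma_v$ of at most $b$ vertices such that $\bP_\beta(|K_{\Sigma_v}|<N)\leq\delta_\eps/2$. Then
\[
\bP_{(1+3\eps)\beta}\bigl(m\leq|K_A|<\lambda N\bigr)\leq2\exp\bigl(9\lambda L_\eps-a\sigma_\eps^{16b}m^\alpha\bigr)
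\]
for every finite nonempty $A\subseteq V$ and all $m,\lambda\geq1$ such that $m\leq|V|/N$ and $4\lambda\leq|V|/N$.
\end{lemma}

\begin{proof}
Let $h=L_\eps/N$. A set of at least $N$ vertices avoids $\cG$ with probability at most $e^{-L_\eps}=\delta_\eps/2$, so \eqref{eq:seeds} holds. A set of fewer than $\lambda N$ vertices avoids $\cG$ with probability at least $e^{-\lambda L_\eps}$.

If $G$ is infinite, let $Z$ be the set of vertices at distance greater than $\lambda N$ from $A$. Then $K_A\cap Z=\varnothing$ whenever $|K_A|<\lambda N$. If $G$ is finite, let $Z$ be a uniformly random set of $z=\lceil|V|/N\rceil$ vertices, independent of everything else. We have $m\leq z\leq2|V|/N\leq|V|/2$. So if $|S|<\lambda N\leq|V|/4$, then
\[
\P(S\cap Z=\varnothing)=\prod_{i=0}^{z-1}\Bigl(1-\frac{|S|}{|V|-i}\Bigr)\geq\Bigl(1-\frac{2|S|}{|V|}\Bigr)^z\geq\exp\Bigl(-\frac{4|S|z}{|V|}\Bigr)\geq e^{-8\lambda}.
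\]
In both cases, conditionally on the event $m\leq|K_A|<\lambda N$, the set $K_A$ avoids $\cG\cup Z$ with probability at least $e^{-9\lambda L_\eps}$. When it does, we have $\Phi(K_A,Z)\geq am^\alpha$ by \eqref{eq:iso}, since $|K_A|,|Z|\geq m$. The claim follows by applying Theorem~\ref{thm:ghostcut} conditionally on $Z$ with $u=am^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\eps_*=\eps/10$ and $\delta=\delta_{\eps_*}/2$. We will take $N\geq16$ to be sufficiently large in terms of $M,a,\alpha,\eps$, and $r$. The constants $C_0,c_0,C_1,c_1$ below depend on these five parameters but \emph{not on $N$}. Write $p=1-e^{-\beta}$, so that $q$ corresponds to $(1+\eps)\beta$. In this proof $K_A(\beta')$ denotes the set $K_A$ at parameter $\beta'$ in the monotone coupling.

We begin with two reductions. If $\beta<1/M$ then $p<1/M$, and counting self-avoiding paths gives $\bE_p|K_v|\leq M+1$ for every $v$. As $|B(v,r)|\leq M^{r+1}$, Markov's inequality then contradicts \eqref{eq:criterion} once $N$ is large. So we may assume that $\beta\geq1/M$. Next, the event in \eqref{eq:conclusion} is empty unless $m^2<|V|$, and the constant $C$ can be chosen at the end so that \eqref{eq:conclusion} is trivial for $m\leq N$. So we may assume that $|V|\geq N^2$.

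\medskip\noindent\emph{The initial scale.}
Let $\beta_0=(1+3\eps_*)\beta$. Applying Lemma~\ref{lem:gap} with $\eps_*$, $\Sigma_v=B(v,r)$, $b=M^{r+1}$, and $\lambda=1$, we obtain positive constants $C_0$ and $c_0$ such that
\begin{equation}\label{eq:initial}
\bP_{\beta_0}\bigl(m\leq|K_A|<N\bigr)\leq C_0\exp(-c_0m^\alpha)
\end{equation}
for every finite nonempty $A$ and every $m\geq1$. (For $m>N$ the event is empty.)

\medskip\noindent\emph{The sequence of scales.}
Starting from $N_0=N$, define
\[
\mu_k=\min\bigl\{N_k,|V|/N_k\bigr\}\qquad\text{and}\qquad N_{k+1}=N_k\,\mu_k^{\alpha/2}
\]
until the first index $k_*$ such that $\mu_{k_*}<N$. If $G$ is infinite then $k_*=\infty$ and $N_k\to\infty$. If $G$ is finite then $k_*<\infty$ and $N_{k_*}>|V|/N$.

Let $\gamma=1+\alpha/2$. For $k<k_*$ with $N_k\leq|V|^{1/2}$ we have $\mu_k=N_k$ and $N_{k+1}=N_k^\gamma$. For $k<k_*$ with $N_k>|V|^{1/2}$ we have $\mu_{k+1}=\mu_k^{1-\alpha/2}$, and so $\mu_k\geq\mu_{k+1}^\gamma$. Considering these two ranges separately shows that
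\begin{equation}\label{eq:lacunary}
\sum_{k<k_*:\ \mu_k\geq x}f(\mu_k)\leq2\sum_{j\geq0}f\bigl(x^{\gamma^j}\bigr)
\end{equation}
for every $x>1$ and every nonincreasing function $f:[x,\infty)\to[0,\infty)$. For $k<k_*$, set
\[
\eps_k=(\log\log\mu_k)^{-2},\qquad b_k=\bigl\lceil\sqrt{\log\mu_k}\,\bigr\rceil,\qquad\text{and}\qquad\beta_{k+1}=(1+3\eps_k)\beta_k.
\]
By \eqref{eq:lacunary} we have $\sum_k\eps_k\leq2\sum_{j\geq0}(\log\log N+j\log\gamma)^{-2}$, which is at most $\eps/10$ when $N$ is large. Consequently
\begin{equation}\label{eq:total}
\beta_k\leq e^{3\eps/5}\beta\leq(1+\eps)\beta\qquad\text{for every $k$.}
\end{equation}
We will prove by induction on $k<k_*$ that
\begin{equation}\label{eq:gap}
\bP_{\beta_{k+1}}\bigl(N_k\leq|K_A|<N_{k+1}\bigr)\leq\exp\bigl(-\mu_k^{\alpha/2}\bigr)\qquad\text{for every finite nonempty $A$.}
\end{equation}

\medskip\noindent\emph{Combining the scales.}
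Let $k\leq k_*$ be finite, and suppose that \eqref{eq:gap} holds at every index $j<k$. We claim that there are positive constants $C_1$ and $c_1$ such that
\begin{equation}\label{eq:combined}
\P\bigl(|K_A(\beta)|\geq m\text{ and }|K_A(\beta_k)|<N_k\bigr)\leq C_1\exp\bigl(-c_1m^{\alpha/4}\bigr)
\end{equation}
for every finite nonempty $A$ and every $m\geq2$ satisfying $N_j\leq|V|/m$ for all $j<k$.

On the event in \eqref{eq:combined}, let $i$ be minimal such that $|K_A(\beta_i)|<N_i$. If $i=0$ then $m\leq|K_A(\beta_0)|<N$. If $i=j+1\geq1$, then monotonicity gives $N_j\leq|K_A(\beta_{j+1})|<N_{j+1}$ and $N_{j+1}>m$. In this case $N_j\geq\sqrt m$, because $N_{j+1}\leq N_j^2$. Since also $|V|/N_j\geq m$, we have $\mu_j\geq\sqrt m$. By \eqref{eq:initial}, \eqref{eq:gap}, and \eqref{eq:lacunary}, the left hand side of \eqref{eq:combined} is therefore at most
\[
C_0\exp(-c_0m^\alpha)+2\sum_{j\geq0}\exp\bigl(-m^{\gamma^j\alpha/4}\bigr),
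\]
which proves the claim.

\medskip\noindent\emph{The induction step.}
Let $k<k_*$ and suppose that \eqref{eq:gap} holds at every smaller index; this assumption is vacuous for $k=0$. Write $\mu=\mu_k\geq N$. For each vertex $v$, choose a connected set $\Sigma_v\ni v$ of exactly $b_k$ vertices. Since $2\leq b_k\leq\mu\leq|V|/N_k$, we may apply \eqref{eq:combined} with $A=\Sigma_v$ and $m=b_k$ to get
\[
\bP_{\beta_k}\bigl(|K_{\Sigma_v}|<N_k\bigr)\leq C_1\exp\bigl(-c_1(\log\mu)^{\alpha/8}\bigr).
\]
On the other hand, \eqref{eq:constants} gives $L_{\eps_k}=O((\log\log\mu)^3)$. So if $N$ is large, then the right hand side is at most $e^{-L_{\eps_k}}=\delta_{\eps_k}/2$ for every possible value $\mu\geq N$.

We may therefore apply Lemma~\ref{lem:gap} with parameters $\beta_k$, $\eps_k$, $b_k$, and $N_k$, taking $m=\mu$ and $\lambda=\mu^{\alpha/2}$. Its remaining hypotheses hold because $4\lambda\leq\mu\leq|V|/N_k$. As $\mu\leq N_k$, we deduce that
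\[
\bP_{\beta_{k+1}}\bigl(N_k\leq|K_A|<N_{k+1}\bigr)\leq2\exp\Bigl(9L_{\eps_k}\mu^{\alpha/2}-a\sigma_{\eps_k}^{16b_k}\mu^\alpha\Bigr).
\]
As $\mu\to\infty$ we have $L_{\eps_k}=\mu^{o(1)}$ and
\[
\sigma_{\eps_k}^{16b_k}=\exp\Bigl(-O\bigl(\sqrt{\log\mu}\,\log\log\log\mu\bigr)\Bigr)=\mu^{-o(1)}.
\]
So if $N$ is large, then the last bound is at most $\exp(-\mu^{\alpha/2})$ for every $\mu\geq N$. None of the conditions imposed on $N$ depends on $k$ or $G$, and the induction is complete.

\medskip\noindent\emph{Conclusion.}
Let $m\geq N$. By \eqref{eq:total} we have $K_A(\beta_k)\subseteq K_A^q$ for every $k$. If $G$ is infinite, then \eqref{eq:conclusion} follows by letting $k\to\infty$ in \eqref{eq:combined}. If $G$ is finite, let $k$ be minimal such that $N_k\geq|V|/m$. Such an index $k\leq k_*$ exists because $N_{k_*}>|V|/N$, and \eqref{eq:conclusion} follows from \eqref{eq:combined} at this index.
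\end{proof}

\section{Proof of Theorem \ref{thm:locality}}\label{sec:locality}

We now return to the parameter $p$. We will use two standard facts about an infinite transitive graph $G$. The first, due to Schonmann \cite{Schonmann}, is that $\theta_G$ is continuous on $(p_c(G),1]$. The second, due to Duminil-Copin and Tassion \cite{DCT}, is that for every $p<p_c(G)$ there is a finite set $S\ni o$ such that
\[
\varphi_p(S):=p\sum_{x\in S}\ \sum_{y\notin S,\,y\sim x}\bP_p(\text{$o$ is connected to $x$ in $S$})<1.
\]

\begin{proof}[Proof of Theorem~\ref{thm:locality}]
Let $p_c(G)<p'<p\leq1$, let $\eps=p-p'$, and let $\delta$ be given by Theorem~\ref{thm:criterion}. Since $G$ almost surely has an infinite cluster at $p'$, there exists $r$ such that $\bP^G_{p'}(|K_{B(o,r)}|=\infty)\geq1-\delta$. Let $N$, $C$, and $c$ be the corresponding constants. The event $\{|K_{B(v,r)}|\geq N\}$ is determined by the ball $B(v,r+N)$, so $G_n$ satisfies \eqref{eq:criterion} at $p'$ for all large $n$. Similarly, for each fixed $m$ and all large $n$, we have $\bP^{G_n}_{p'}(|K_v|\geq m)\geq\theta_G(p')$ for every $v\in V_n$. Applying \eqref{eq:conclusion} with $A=\{v\}$, we obtain
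\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\inf_{v\in V_n}\bP_p^{G_n}\bigl(|K_v|\geq|V_n|/m\bigr)\geq\theta_G(p')-C\exp\bigl(-cm^{\alpha/4}\bigr)
\end{equation}
for every $m\geq1$.

We first prove item 2. Since $|V_n|\to\infty$, for all fixed $m$, $j$, and $p$ we have
\[
\bP_p^{G_n}\bigl(|K_v|\geq|V_n|/m\bigr)\leq\bP_p^{G_n}(|K_v|\geq j)=\bP_p^G(|K_o|\geq j)
\]
for all large $n$ and all $v\in V_n$. The right hand side tends to $\theta_G(p)$ as $j\to\infty$. This proves the required upper bound, and settles the case $p<p_c(G)$. For $p>p_c(G)$, the matching lower bound follows from \eqref{eq:liminf} by letting $m\to\infty$ and then $p'\uparrow p$.

Now suppose that the $G_n$ are infinite. The right hand side of \eqref{eq:liminf} is positive for large $m$, so $\limsup_np_c(G_n)\leq p_c(G)$. The reverse inequality is the usual argument of \cite{DCT}. Let $p<p_c(G)$ and choose $\rho$ and $S\subseteq B(o,\rho)$ with $\varphi_p(S)<1$. For large $n$, every vertex of $G_n$ is the root of a copy of $S$ with the same value of $\varphi_p$. Let $f(k)$ be the supremum over $v\in V_n$ of the probability that $v$ is connected to a vertex at distance at least $k$. Decomposing an open path at its first exit from the copy of $S$ and using the BK inequality gives $f(k+\rho+1)\leq\varphi_p(S)f(k)$. Hence $f(k)\to0$ and $p_c(G_n)\geq p$.
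\end{proof}

Corollary~\ref{cor:girth} is the case in which $G$ is the $d$-regular tree.

\subsection{Transitive graphs}

To recover Schramm's conjecture we need two geometric results. Let $G$ be an infinite transitive graph, and let $\rho(x)$ be the least radius of a ball in $G$ with at least $x$ vertices. Then $|\partial W|\geq|W|/(2\rho(2|W|))$ for every finite nonempty $W$ \cite[Lemma 10.46]{LP}. Moreover, a theorem of Tessera and Tointon \cite[Corollary 1.5]{TT} provides a universal $r_0$ such that if $|B(o,r)|\leq r^{3/2}$ for some $r\geq r_0$, then $G$ has linear growth, i.e.\ is one-dimensional. Together these show that there is a universal $a_0>0$ such that every infinite transitive graph of degree at most $M$ that is not one-dimensional belongs to $\fG(M,a_0,1/3)$. Theorem~\ref{thm:locality} thus implies the main theorem of \cite{EH}. This is the only point at which structure theory is used, and it is not needed for sequences with a uniform superlinear polynomial lower bound on their growth, such as those considered in \cite{Hut20}.

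\begin{proof}[Proof of Corollary~\ref{cor:damage}]
Let $M$ be the degree of $G$. By transitivity there exists $\ell$ such that each edge lies on a cycle of length at most $\ell$. Fix such a cycle through each edge of $F$. If $R>2\ell$ then these cycles are disjoint, so $G\setminus F$ is connected. A cycle crosses $\partial W$ an even number of times, so at most half of the edges of $\partial W$ lie in $F$, for any finite $W$. Hence $G\setminus F\in\fG(M,a_0/2,1/3)$.

We may assume that $p:=p_c(G)+\eps/2<1$. Let $\delta$ be given by Theorem~\ref{thm:criterion} for $\eps/2$, choose $r$ such that $\bP^G_p(|K_{B(o,r)}|<\infty)\leq(1-p)\delta$, and let $N$ be the constant corresponding to the radius $r+\ell$. Let $R>2(r+N+\ell)$. For each $v$, the ball of radius $r+N$ around $v$ in $G$ contains at most one edge of $F$, and the ball $B$ of radius $r$ around $v$ in $G$ is contained in the ball of radius $r+\ell$ around $v$ in $G\setminus F$. Deleting an edge is the same as conditioning it to be closed, so
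\[
\bP_p^{G\setminus F}(|K_B|<N)\leq(1-p)^{-1}\,\bP_p^G(|K_B|<N)\leq\delta.
\]
Thus $G\setminus F$ satisfies \eqref{eq:criterion} with radius $r+\ell$, and $p_c(G\setminus F)\leq p+\eps/2$ by Remark~\ref{rem:uniform}.
\end{proof}

\section{Closing remarks}

\begin{remark}\label{rem:growth}
We sketch why volume growth cannot replace isoperimetry once transitivity is dropped. Take $d$-regular expanders $X_1,X_2,\ldots$ of girth at least $g$, with $\log|X_{i+1}|$ about twice $\log|X_i|$. Link $X_i$ to $X_{i+1}$ by deleting one edge from each and reconnecting the four endpoints crosswise, choosing the two deleted edges within each $X_i$ far apart. The resulting $d$-regular graphs have uniformly exponential growth and converge uniformly locally to the tree as $g\to\infty$. Each has infinitely many disjoint cutsets of size two, and hence has $p_c=1$. We do not know the weakest isoperimetric inequality under which Theorem~\ref{thm:locality} holds.
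\end{remark}

\begin{remark}
Take $r=0$ and $\eps=1$ in Theorem~\ref{thm:criterion}. In an infinite connected graph every vertex lies in a subtree with $N$ vertices, so \eqref{eq:criterion} holds for $p=1-\delta/N$. It follows that $p_c\leq1-(\delta/N)^2$ for all infinite graphs in $\fG(M,a,\alpha)$. That isoperimetric dimension greater than one should imply $p_c<1$ was suggested by Benjamini and Schramm \cite{BS}. We claim no novelty for this consequence; see Hartarsky, Severo, and Teixeira \cite{HST} for recent work deriving percolation from weighted isoperimetric inequalities.
\end{remark}

\begin{remark}
It has recently been proven that $\theta_G(p_c)=0$ for every transitive graph with $p_c<1$ \cite{OpenAI}. For such $G$, the upper bound in the proof above shows that item 2 of Theorem~\ref{thm:locality} also holds at $p=p_c(G)$. Our method, which relies on sprinkling, gives no information about critical percolation by itself. In particular, it does not yield the power-law tail at $p_c$ that is obtained in \cite{Hut20} under exponential growth.
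\end{remark}

\begin{remark}
We leave open whether \eqref{eq:criterion} can be weakened to the assumption that $\bP_p(|K_v|\geq N)$ is bounded below uniformly in $v$, as is possible for transitive graphs \cite{EH}. We also leave open whether the cluster of linear size in item 2 of Theorem~\ref{thm:locality} is unique.
\end{remark}

\end{document}
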